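# Canonical pencils, elliptic surfaces and canonical maps onto cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article we determine the structure of surfaces of general type with large geometric genus whose canonical image is a curve or a cone. Every such surface is a cover of degree at most $6$ of an elliptic surface, and its canonical forms, except possibly one, come from that surface. It follows that canonical pencils have genus at most $4$, that canonical maps onto cones have degree at most $6$, and that the slopes of canonical pencils of genus $2$ have exactly five limit values. The main ingredient is a general result on simple abelian varieties over the function field of a curve. Their height is bounded linearly by the genus of the curve and the degree of any nonzero quotient of the Hodge bundle.

## Introduction

Canonical maps with a small image govern the borders of the geography of surfaces of general type. After the work of Horikawa and Konno in degrees $2$ and $3$, Gallego and Purnaprajna [GP] classified the quadruple Galois canonical covers of surfaces of minimal degree. Abelian covers of higher degree are studied in [DG]. The singular targets are cones, and [GP] asks how large the degree of a canonical cover of a cone can be.

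Those papers assume that the canonical system is free. Mendes Lopes, Pardini and Pignatelli [MPP] treat odd degrees assuming that the general canonical curve is smooth. Without such hypotheses, the problem for cones is tied to an older one, because the hyperplanes through the vertex cut out an almost complete canonical system composed with a pencil.

Canonical pencils were first studied systematically by Beauville [Be], who showed that for $\chi(\mathcal O_X)\ge 21$ they are fibrations of genus $2\le g\le5$. Xiao bounded the irregularity [Xi2], studied the case $g=2$ [Xi1], and conjectured that $g=5$ does not occur for large $p_g$. Sun [Su] obtained numerical restrictions in that case. The classical examples of genus $2$ are built from curves that cover elliptic curves. We show that this is forced, in every genus. The next statement gathers Corollaries 4.2 and 5.1, Theorems 5.2 and 6.1, and Proposition 6.2.

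**Theorem A.** *There is an integer $p_0$ with the following property. Let $X$ be a minimal surface of general type with $p_g\ge p_0$, let $\varphi$ be its canonical map and let $W$ be the image of $\varphi$.*

1) *If $W$ is a curve, the canonical pencil is a fibration $X\to B$ of genus $g\le4$. It factors through a rational map $X\dashrightarrow Y$ of degree $N\le6$ onto an elliptic surface $Y\to B$ with $p_g(Y)=p_g(X)$.*

2) *If moreover $g=2$, then $K_X^2=(7-6/N)\,p_g+O(1)$. Each of the limit slopes $4,\ 5,\ \frac{11}2,\ \frac{29}5,\ 6$ occurs.*

3) *If $W$ is a two-dimensional cone, the ruling induces a fibration of genus at most $4$ that factors as in 1), with $p_g(Y)\ge p_g(X)-1$. In particular $\deg\varphi\le6$.*

4) *If $W$ is a surface and $\deg\varphi\ge7$, then $W$ is ruled by lines and the ruling induces a fibration. Up to isogeny, the Jacobian of its generic fibre is the product of an abelian surface and an abelian variety of bounded height.*

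The bound $N\le6$ is sharp. The bound $g\le 4$ is Xiao's conjecture. A proof of it by other methods was put forward by X. Chen [Ch], and we claim no priority for that consequence. To our knowledge the factorization through $Y$, which implies it in a few lines, is new even for $g=2$.

Theorem A rests on a result about abelian varieties (Theorem 3.1).

**Theorem B.** *For each $g$ there is a constant $C$ with the following property. Let $B$ be a smooth projective complex curve of genus $b$, and let $A$ be a simple abelian variety of dimension at most $g$ over $\mathbb C(B)$. If $U$ is a nonzero quotient of the Hodge bundle $E(A)$, then*
$$\deg E(A)\le C\,(\deg U+b+1).$$

Fujita [Fu] showed that the Hodge bundle is the sum of an ample bundle and a unitary flat one. Theorem B is a counterpart for quotients whose degree is small rather than zero, and it produces abelian subvarieties, in the spirit of [MW]. The term $b$ cannot be dropped, as one sees by base changing the examples of Catanese and Dettweiler [CD].

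Our constants are not effective. We also do not settle whether canonical maps of degree $7$ have bounded invariants (see [MP], §5). Parts 3) and 4) exclude cones and lead to the following

**Question.** Is there a family of curves, over a rational or elliptic base, whose Jacobians are isogenous to $P_t\times A$, where $A$ is fixed and $P_t$ is a varying abelian surface whose $1$-forms define a map of degree $7$ on the curve?

The strategy is as follows. A sequence of counterexamples to Theorem B gives curves in a Grassmann bundle over a Siegel modular variety. On their Zariski closure, the determinant of the universal quotient has a semipositive curvature form, and the quotient is flat along the null directions of this form. Playing such a foliation against a Zariski dense sequence of curves is reminiscent of the use of the Betti form in [CGHX].

The main point (Propositions 2.3 and 2.4) is that the loci where the monodromy acts nontrivially are negligible with respect to this form. Hence the curves meet them rarely, which contradicts Arakelov's inequality. Once an elliptic factor has split off, Szpiro's inequality gives $N\le6$. The level structure used in this last step appears, for genus $2$, in [Xi1].

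## 1. Background material

**Convention.** We work over $\mathbb C$.

**Notation.**

1) $X$ is a minimal surface of general type, with canonical divisor $K$ and canonical map $\varphi$. We use freely the inequalities $2p_g-4\le K^2\le9\chi(\mathcal O_X)\le 9(p_g+1)$.

2) $B$ is a smooth projective curve of genus $b$.

3) If $A$ is an abelian variety over $\mathbb C(B)$, then $E(A)$ is the conormal bundle of the zero section of its Néron model. We put $h(A)=\deg E(A)$, and $s(A)$ is the number of points of bad reduction.

**Proposition 1.1.** *Let $A$ be an abelian variety of dimension $g$ over $\mathbb C(B)$.*

1) *$E(A)$ is nef, isogenies induce isomorphisms of Hodge bundles, and $E(A\times A')=E(A)\oplus E(A')$. If $J$ is the Jacobian of the generic fibre of a fibration $f$ from a smooth surface onto $B$, then $E(J)=f_*\omega_f$.*

2) *Let $\pi:\tilde B\to B$ be finite, and let $\tilde A$ be the pullback of $A$. There is a natural injection $E(\tilde A)\to\pi^*E(A)$. It is not an isomorphism at the points where $\tilde A$ is semistable and $A$ is not.*

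3) *$h(A)\le 2g\,(b+s(A))$.*

4) *$s(A)\le c_g\,h(A)$, where $c_g$ depends only on $g$.*

5) *If $g=1$ and $h(A)>0$, then the minimal discriminant has degree $12h(A)$ and $12h(A)\le6(2b-2+\deg\mathfrak f)$, where $\mathfrak f$ is the conductor.*

*Sketch of proof.* These facts are standard. For 1) and 2) see [Fu] and [BLR]. Part 5) is Szpiro's inequality; see [HS].

For 3) and 4), let $\pi$ be the Galois cover that trivializes $A[3]$. It is étale over the points of good reduction, and $\tilde A$ is semistable. The Arakelov inequality [De2] gives $h(\tilde A)/\deg\pi\le\frac g2(2b+s(A))$. Each bad point adds at most $g$ to the difference $h(A)-h(\tilde A)/\deg\pi$. This gives 3).

For 4), Zarhin's trick allows us to assume that $A$ is principally polarized. By 2), at most $\deg\pi\cdot h(A)$ points are not semistable. The other bad points lie under points of $\tilde B$ that map to the boundary of the Satake compactification. There are $O(h(\tilde A))$ of these, because the determinant of the Hodge bundle is ample on that compactification [FC]. ∎

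## 2. The null directions of a quotient of the Hodge bundle

Throughout this section $M$ is a smooth projective variety of dimension $n$, $D$ is a simple normal crossing divisor, and $M^\circ=M\setminus D$. We fix a principally polarized abelian scheme over $M^\circ$ whose local monodromies around $D$ are unipotent. Let $\mathbb V$ be its first cohomology with complex coefficients, let $\langle\,,\rangle$ be the polarization, and let $\mathcal E$ be the canonical extension of the Hodge bundle. We fix also an exact sequence of vector bundles on $M$,
$$0\to\mathcal V\to\mathcal E\to\mathcal U\to0,\qquad \mathcal U\ne 0,$$
and put $\mathcal L=\det\mathcal U$. The bundle $\mathcal E$ is nef [Ka], hence so is $\mathcal L$.

Over $M^\circ$ we identify $\mathcal U$ with the orthogonal complement $\mathcal V^\perp\subset\mathcal E$ for the Hodge metric. Let $\omega$ be the Chern form of the induced metric on $\mathcal L$. By Griffiths' curvature formula, up to a positive constant,
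$$\omega(\xi,\bar\xi)=\|\theta_\xi|_{\mathcal V^\perp}\|^2+\|\sigma_\xi\|^2. \tag{2.0.1}$$
Here $\theta$ is the Higgs field and $\sigma$ is the second fundamental form of $\mathcal V\subset\mathcal E$.

If $u$ is a smooth section of $\mathcal V^\perp$, then modulo $\mathcal V^\perp$ one has $\nabla_\xi u=\theta_\xi u$ and $\nabla_{\bar\xi}u=-\sigma_\xi^*u$. Therefore $\omega\ge0$, and

$$\text{the subspace }\mathcal V^\perp\subset\mathbb V\text{ has zero derivative along }\ker\omega. \tag{2.0.2}$$

Let $\nu$ be the maximal rank of $\omega$. Let $\mathbb W\subset\mathbb V$ be the local system spanned by the parallel transports of all the spaces $\mathcal V_y^\perp$. Since $\mathcal V^\perp$ is real analytic, on the universal cover $\mathbb W$ is already spanned by the $\mathcal V_y^\perp$ with $y$ in any nonempty open set.

Put $\ell=-\log\|s_D\|^2$, where $s_D$ is an equation of $D$ and the smooth metric is chosen so that $\ell\ge2$. In local frames of $\mathcal E$, the Hodge metric and its inverse are bounded by powers of $\ell$ (see [FC], [Ko]). Hence
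$$\omega=\omega_0+dd^c\phi,\qquad |\phi|=O(\log\ell), \tag{2.0.3}$$
where $\omega_0$ is a smooth form on $M$ representing $c_1(\mathcal L)$.

Fix a smooth nonincreasing function $\chi$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put $\chi_R=\chi(\ell/R)$. Part 2) of the next lemma is a case of a theorem of Kollár [Ko]. We give the proof because we also need part 1).

**Lemma 2.1.**

1) *If $S$ is a smooth closed positive $(n-1,n-1)$-form on $M^\circ$ of finite mass, then $\int|S\wedge dd^c\chi_R|=O(1/R)$.*

2) *For smooth closed $(1,1)$-forms $\kappa_1,\dots,\kappa_{n-j}$ on $M$,*
$$\int_{M^\circ}\omega^j\wedge\kappa_1\wedge\dots\wedge\kappa_{n-j}=\mathcal L^j\cdot[\kappa_1]\cdots[\kappa_{n-j}].$$

*Proof.* Choose $\psi$ with $\psi''(x)=-\chi(x/2R)$ and $\psi'=0$ on $[4R,\infty)$. Then $0\le\psi'\le4R$ on $[0,\infty)$. As $\psi(\ell)$ is constant near $D$, Stokes' theorem gives $\int S\wedge dd^c\psi(\ell)=0$. Since $dd^c\ell$ extends smoothly to $M$, it follows that
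$$\int_{\ell\le2R}S\wedge d\ell\wedge d^c\ell\le\int\psi'(\ell)\,S\wedge dd^c\ell=O(R).$$
Now 1) follows from $dd^c\chi_R=R^{-1}\chi'\,dd^c\ell+R^{-2}\chi''\,d\ell\wedge d^c\ell$.

For 2) we may assume that the $\kappa_i$ are Kähler forms, and we argue by induction on $j$. The form $S=\omega^{j-1}\wedge\kappa_1\wedge\dots\wedge\kappa_{n-j}$ has finite mass. By 1) and (2.0.3),
$$\int\chi_R\,S\wedge(\omega-\omega_0)=\int\phi\,S\wedge dd^c\chi_R=O(\log R/R).$$
Letting $R\to\infty$ gives $\int S\wedge\omega=\int S\wedge\omega_0$, and the induction hypothesis applies to the right side. ∎

This proof uses only $\omega\ge0$ and (2.0.3). So it applies after a blowing up, and on smooth subvarieties not contained in $D$. It also applies to $\mathcal L\otimes\det\mathcal E$.

Let $D_0$ be a smooth prime divisor on $M$, or on a smooth blowing up of $M$, and let $H$ be an ample divisor there. We call $D_0$ *negligible* if for every $m$ there is a $k\geq 0$ such that $k\mathcal L+H-mD_0$ is big.

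**Lemma 2.2.** *If $\mathcal L^j\cdot D_0\cdot H^{n-1-j}=0$ for $\nu\le j\le n-1$, then $D_0$ is negligible.*

*Proof.* Choose $a$ such that $aH$ and $aH+D_0$ are very ample, and put $\Delta=k\mathcal L+H$. Subtracting $D_0$ one copy at a time gives
$$h^0(t(\Delta-mD_0))\ge h^0(t\Delta)-tm\,h^0\big(D_0,\,t(\Delta+maH)|_{D_0}\big).$$
Hence
$$\operatorname{vol}(\Delta-mD_0)\ge\Delta^n-nm\,(\Delta+maH)^{n-1}\cdot D_0 .$$
By Lemma 2.1, $\mathcal L^\nu\cdot H^{n-\nu}>0$, so the first term grows at least like $k^\nu$. The second term is $O(k^{\nu-1})$ by hypothesis. ∎

**Proposition 2.3.** *Let $D_0$ be a component of $D$ whose local monodromy $T$ acts nontrivially on $\mathbb W$. Then $D_0$ is negligible.*

*Proof.* If $\nu=n$ there is nothing to check in Lemma 2.2. Otherwise, since $\omega^{\nu+1}=0$, Lemma 2.1 leaves only the case $j=\nu$.

The monodromy $T$ defines a flat automorphism of $\mathbb V$ on $\Omega\setminus D$, where $\Omega$ is a small connected neighbourhood of $D_0$. Put $\mathsf n=T-1$. Then $\mathsf n^2=0$, and the form $\langle\mathsf nx,x\rangle$ on $\mathbb V_{\mathbb R}$ is semidefinite with kernel $\ker\mathsf n$. For $y\in\Omega\setminus D$ set
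$$\rho(y)=\Big|\sum_i\langle\mathsf nu_i,\bar u_i\rangle\Big|,$$
where $(u_i)$ is an orthonormal basis of $\mathcal V_y^\perp$. This real analytic function has three properties.

(a) *It is not identically zero.* Otherwise $\mathsf n$ would kill every $\mathcal V_y^\perp$, hence $\mathbb W$.

(b) *It satisfies $d\rho\wedge\omega^\nu=0$.* On $\mathcal E$ the Hodge metric is the restriction of a flat Hermitian form. So $\rho(y)$ depends only on the subspace $\mathcal V_y^\perp\subset\mathbb V$, and $d\rho$ vanishes on $\ker\omega$ by (2.0.2).

(c) *It tends to zero uniformly at $D_0$.* In a polydisc where $D_0=\{t_1=0\}$, the loop around $D_0$ through $y$ has Poincaré length $O(1/|\log|t_1||)$. By the Schwarz lemma for the period map, the Hodge operator norms of $T^{\pm1}=1\pm\mathsf n$ at $y$ tend to $1$. By the parallelogram law, the norm of $\mathsf n$ tends to $0$.

Let $v$ be a smooth function on $M\setminus D_0$, supported in a compact subset of $\Omega$, that equals $-\log\|s_{D_0}\|^2$ near $D_0$. Then $dd^cv$ extends to a smooth form representing $D_0$. Let $\kappa$ be a Kähler form in the class of $H$, and put $S=\omega^\nu\wedge\kappa^{n-1-\nu}$. By Lemma 2.1,
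$$\mathcal L^\nu\cdot D_0\cdot H^{n-1-\nu}=\int S\wedge dd^cv .$$

For $\delta>0$ put $S_\delta=(1-\chi(\rho/\delta))\,S$. This form is closed by (b), and $v$ is bounded on its support by (c). Hence, by Lemma 2.1, 1),
$$\int\chi_R\,S_\delta\wedge dd^cv=\int v\,S_\delta\wedge dd^c\chi_R=O(1/R).$$
So $\int S_\delta\wedge dd^cv=0$. By (a) the zero set of $\rho$ has measure zero. Letting $\delta\to0$, dominated convergence gives $\int S\wedge dd^cv=0$. ∎

**Proposition 2.4.** *Let $\gamma$ be an automorphism of finite order of all the data above. Let $Z\not\subset D$ be a component of its fixed locus in $M$. Assume that $\gamma$ acts trivially on $\mathcal U|_Z$ and nontrivially on $\mathbb W|_{Z\cap M^\circ}$. Then $Z\ne M$, and the exceptional divisor of the blowing up of $Z$ is negligible.*

If $Z$ is a divisor, the exceptional divisor is understood to be $Z$ itself.

*Proof.* Suppose that $\omega|_Z$ has rank $\nu$ at some $z\in Z\cap M^\circ$. Then $\omega$ has constant rank near $z$. As $\omega$ is closed, its kernel defines a foliation there. The map $T_zZ\to T_zM/\ker\omega$ is surjective, so the local leaves that meet $Z$ fill a neighbourhood of $z$.

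By (2.0.2), $\mathcal V^\perp$ is constant along these leaves. Hence $\mathbb W_z$ is spanned by the spaces $\mathcal V^\perp_{z'}$ with $z'\in Z$ near $z$. The automorphism $\gamma$ acts on $\mathbb V|_Z$ flatly, and trivially on each $\mathcal V_{z'}^\perp\cong\mathcal U_{z'}$. So it acts trivially on $\mathbb W|_Z$, a contradiction.

Thus $\omega|_Z$ has rank less than $\nu$ everywhere. In particular $Z\ne M$. The pullback of $\omega$ to the exceptional divisor also has rank less than $\nu$. By Lemma 2.1 on that divisor, the hypothesis of Lemma 2.2 holds. ∎

## 3. Hodge bundles with a small quotient

**Theorem 3.1.** *For each $g$ there is a constant $C$ such that $h(A)\le C(\deg U+b+1)$ for every $B$, every simple abelian variety $A$ of dimension at most $g$ over $\mathbb C(B)$, and every nonzero quotient bundle $U$ of $E(A)$.*

*Proof.* Otherwise there is a sequence $(B_i,A_i,U_i)$ with
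$$\deg U_i+b_i+1=o(h_i),\qquad h_i=h(A_i).$$
We will show that $s(A_i)=o(h_i)$, which contradicts Proposition 1.1, 3). We pass to subsequences freely.

*Step 1: reductions.* Replace $A_i$ by $(A_i\times A_i^\vee)^4$, which is principally polarized and isogenous to $A_i^8$. The bundle $U_i$ is still a quotient of the Hodge bundle.

The rational local system $H^1(A_i,\mathbb Q)$ is isotypic. Indeed it is semisimple, and its isotypic components are subvariations of Hodge structure [De1], so they come from abelian subvarieties. Its irreducible complex constituents are therefore Galois conjugate. Consequently:

(3.1.1) *A monodromy element that acts trivially on a nonzero sub-local system of $H^1(A_i,\mathbb C)$ acts trivially on all of $H^1(A_i,\mathbb C)$.*

Let $\pi_i:\tilde B_i\to B_i$ be the Galois cover that trivializes $A_i[3]$. We may assume that the dimension $g'$ of $A_i$, the rank of $U_i$ and the Galois group $G\subset Sp_{2g'}(\mathbb F_3)$ do not depend on $i$.

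*Step 2: the parameter variety.* Let $\mathcal G$ be the Grassmann bundle of quotients of the Hodge bundle, of the given rank, over the fine moduli space $\mathcal A_{g',3}$. The group $G$ acts on $\mathcal G$ and on the universal family. Our data give equivariant rational maps $\tilde B_i\dashrightarrow\mathcal G$.

Choose a closed subset of $\mathcal G$ that is minimal among those containing the images of infinitely many $\tilde B_i$, and discard the other indices. This subset is irreducible and $G$-stable. Each of its proper closed subsets contains only finitely many of the images.

By equivariant resolution and compactification we obtain data $(M,D,\mathbb V,\mathcal E\to\mathcal U)$ as in Section 2, with an action of $G$. Here $M^\circ\to\mathcal A_{g',3}$ is proper, and $M^\circ\to\mathcal G$ is birational onto its image. The local monodromies are unipotent because of the level structure, and $\mathbb W$ is $G$-stable.

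For almost all $i$ we get equivariant morphisms $\iota_i:\tilde B_i\to M$. Any effective divisor on $M$, or on a blowing up of $M$, has nonnegative degree on almost all $\tilde B_i$. The local system $\iota_i^*\mathbb W$ descends to a nonzero sub-local system of $H^1(A_i,\mathbb C)$, to which (3.1.1) applies.

*Step 3: degrees.* We have $\iota_i^*\mathcal E=E(\tilde A_i)$. Proposition 1.1, 2) gives equivariant injections
$$\iota_i^*\mathcal E\to\pi_i^*E(A_i),\qquad \iota_i^*\mathcal U\to\pi_i^*U_i. \tag{3.1.2}$$
Hence $\det\mathcal E\cdot\tilde B_i=O(h_i)$ and $0\le\mathcal L\cdot\tilde B_i=o(h_i)$.

By (2.0.1), a null vector for the curvature of $\mathcal L\otimes\det\mathcal E$ has $\theta_\xi=0$ and $\sigma_\xi=0$. Such a vector has zero image in $\mathcal G$. So this curvature is positive definite at a general point, and the nef bundle $\mathcal L\otimes\det\mathcal E$ is big by Lemma 2.1. It follows that $H\cdot\tilde B_i=O(h_i)$ for every ample $H$ on $M$ or on a blowing up of $M$.

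If $D_0$ is negligible, then for each $m$ there is a $k$ with
$$m\,D_0\cdot\tilde B_i\le k\,\mathcal L\cdot\tilde B_i+H\cdot\tilde B_i$$
for almost all $i$. Since $m$ is arbitrary,
$$D_0\cdot\tilde B_i=o(h_i)\quad\text{for every negligible }D_0. \tag{3.1.3}$$

*Step 4: counting bad points.* Let $x\in B_i$ be a point of bad reduction. Choose $\tilde x\in\tilde B_i$ over it, let $\gamma\in G$ generate its inertia group, and put $y=\iota_i(\tilde x)$. There are three cases.

*Case 1: $y\in D$.* By properness $\tilde A_i$ has bad reduction at $\tilde x$, so the monodromy around $\tilde x$ is nontrivial. By (3.1.1) it is nontrivial on $\mathbb W$. This monodromy is a product of powers of the local monodromies of the components of $D$ through $y$. One of these components is therefore negligible, by Proposition 2.3. By (3.1.3) there are $o(h_i)$ such points.

*Case 2: $y\in M^\circ$ and $\gamma$ acts nontrivially on $\mathcal U_y$.* The inertia acts trivially on the fibre of $\pi_i^*U_i$ at $\tilde x$. So the second map in (3.1.2) is not an isomorphism at $\tilde x$. There are at most $|G|\deg U_i=o(h_i)$ such points.

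*Case 3: $y\in M^\circ$ and $\gamma$ acts trivially on $\mathcal U_y$.* The monodromy around $x$ is given by the action of $\gamma$ on $\mathbb V_y$. It is nontrivial, hence nontrivial on $\mathbb W_y$ by (3.1.1). The component $Z$ of the fixed locus of $\gamma$ through $y$ therefore satisfies the hypotheses of Proposition 2.4. There are finitely many pairs $(\gamma,Z)$. Applying (3.1.3) on the blowing up of each $Z$, we find $o(h_i)$ such points.

Thus $s(A_i)=o(h_i)$. ∎

**Corollary 3.2.** *For each $g$ there is a constant $C'$ with the following property. Let $J$ be an abelian variety of dimension at most $g$ over $\mathbb C(B)$, and let $V\subset E(J)$ be a subbundle with quotient $U$. Then there is an abelian subvariety $A\subset J$ such that*
$$E(J/A)\subset V\qquad\text{and}\qquad h(A)\le C'(\deg U+b+1).$$

*Proof.* Choose simple abelian subvarieties $A_j\subset J$ such that $\prod A_j\to J$ is an isogeny. Then $E(J)=\bigoplus E(A_j)$. Let $A$ be the sum of those $A_j$ for which $E(A_j)\to U$ is nonzero. The bundle $E(J/A)$ is the sum of the remaining summands, so it lies in $V$.

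Since $U$ is nef, the image of $E(A_j)$ in $U$ has degree at most $\deg U$. Now apply Theorem 3.1 to each $A_j\subset A$. ∎

## 4. Canonical pencils

We treat a slightly more general situation, which also covers cones.

**Theorem 4.1.** *There are $\varepsilon>0$ and $p_0$ with the following property. Assume that $p_g\ge p_0$. Let $\Lambda\subset H^0(K)$ be a subspace of dimension at least $(1-\varepsilon)p_g$ that defines a map with one-dimensional image. Then:*

1) *the pencil induced by $\Lambda$ is a fibration $f:X\to B$;*

2) *$f$ factors through a rational map $X\dashrightarrow Y$ of degree $N\le6$ onto an elliptic surface $Y\to B$, and $\Lambda$ is pulled back from $H^0(K_Y)$;*

3) *the fibres of $f$ have genus $g\le4$.*

*Proof.* Throughout, $\varepsilon$ is small and $p_0$ is large.

*Step 1: the fibration.* Let $F$ be a general member of the pencil given by Stein factorization. Then $K\equiv aF+Z$ numerically, where $a\ge\dim\Lambda-1$ and $Z\ge0$ is the fixed part of $\Lambda$. As $aK\cdot F\le K^2\le9(p_g+1)$, we get $K\cdot F\le9$. By the index theorem, $F^2\le81/K^2<1$. Hence the pencil is a fibration, of genus $2\le g\le5$.

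*Step 2: the elliptic quotient.* Let $J$ be the Jacobian of the generic fibre and put $E=E(J)$, so that $H^0(K)=H^0(E\otimes\omega_B)$. There is a line subbundle $L\subset E$ with $\Lambda\subset H^0(L\otimes\omega_B)$. Put $U=E/L$.

By Riemann–Roch, $p_g\ge g(b-1)$. If $\deg L\le0$, then $\dim\Lambda\le b\le p_g/2+1$, which is false. So $h^1(L\otimes\omega_B)=0$, and
$$\deg U+(g-1)(b-1)\le h^0(U\otimes\omega_B)\le p_g-\dim\Lambda\le\varepsilon p_g. \tag{4.1.1}$$
Putting $\eta=\varepsilon p_g+5$, we obtain
$$\deg U+b+1\le\eta,\qquad \deg L\ge p_g-2\eta .$$

Corollary 3.2 gives $A\subset J$ with $E(J/A)\subset L$ and $h(A)\le C'\eta<h(J)$. Hence $A\ne J$. So $J/A$ is an elliptic curve, $E(J/A)=L$, and $h(A)=\deg U$.

The generic fibre of $f$ maps onto $\operatorname{Pic}^1/A$, which is a curve of genus one with Jacobian $J/A$. Let $Y\to B$ be the relatively minimal model of this curve, and let $N$ be the degree of $X\dashrightarrow Y$. By Proposition 1.1, 1), pulling back identifies $H^0(K_Y)$ with $H^0(L\otimes\omega_B)$.

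*Step 3: $N\le6$.* Let $P\subset J$ be the image of the dual of $J\to J/A$. The composition $P\to J/A$ is multiplication by $N$, so
$$P\cap A=P[N].$$
Hence $P[N]$ is unramified wherever $A$ has good reduction. For $N\ge3$ this forces $P$ to have reduction of type $I_m$, with $N\mid m$, at those points.

The discriminant of $P$ has degree $12\deg L$. Its conductor therefore has degree at most $12\deg L/N+2s(A)$. Szpiro's inequality gives
$$(1-6/N)\deg L\le b-1+s(A).$$
By Proposition 1.1, 4), the right side is $O(\eta)$. Since $\deg L\ge p_g-2\eta$, the case $N\ge7$ is impossible.

*Step 4: $g\le4$.* Write the horizontal part of $Z$ as $\sum m_j\Gamma_j$ and put $e_j=\Gamma_j\cdot F$. On a general fibre, $Z$ cuts the ramification divisor of the map to the fibre of $Y$. Hence $m_j+1\le N\le6$ and $\sum m_je_j=2g-2$. By adjunction,
$$K\cdot\Gamma_j\ge ae_j+m_j\Gamma_j^2\ge ae_j-m_j(K\cdot\Gamma_j+2).$$
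So $K\cdot\Gamma_j\ge ae_j/6-2$, and
$$K^2\ge(2g-2)a+\sum m_jK\cdot\Gamma_j\ge\tfrac76(2g-2)a-16 .$$
For $g=5$ this reads $K^2\ge\frac{28}3a-16$, which contradicts $K^2\le9(p_g+1)$. ∎

Taking $\Lambda=H^0(K)$ and using (4.1.1), we get:

**Corollary 4.2.** *If $p_g\ge p_0$ and $\varphi$ is composed with a pencil, then $g\le4$ and $X$ is a cover of degree $N\le6$ of an elliptic surface $Y$ with $p_g(Y)=p_g(X)$. Moreover $b\le1$ and $h(A)\le g-1$.* ∎

## 5. Canonical maps onto cones and scrolls

In this section the canonical image $W$ is a surface. Nothing is assumed about the base locus of $|K|$ or the monodromy of $\varphi$. We may enlarge $p_0$.

**Corollary 5.1.** *Let $p_g\ge p_0$. Assume that $W$ is a cone, or a rational normal scroll $S(e_1,e_2)$ with $e_1+1\le\varepsilon p_g$. Then the ruling induces a fibration as in Theorem 4.1, and $\deg\varphi\le6$. If $W$ is a cone, then $p_g(Y)\ge p_g-1$.*

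*Proof.* Apply Theorem 4.1 to the hyperplanes containing the vertex, or the directrix of degree $e_1$. Since $\deg L\ge3$, the bundle $L\otimes\omega_B$ is very ample. So $\varphi$ separates general fibres, and $\deg\varphi\le K\cdot F\le6$. ∎

Xiao [Xi3] proved that $\deg\varphi\le8$ if $p_g>132$. The two highest degrees are governed by abelian surfaces.

**Theorem 5.2.** *There is a constant $c$ with the following property. If $p_g\ge p_0$ and $\deg\varphi\ge7$, then $W$ is ruled by lines and the ruling induces a fibration of genus $g\ge5$. The Jacobian $J$ of its generic fibre contains an abelian subvariety $A$ with $h(A)\le c$ and $\dim J/A=2$. On the generic fibre, $\varphi$ is given by the $1$-forms of $J/A$.*

*Proof.* We have $\deg W\le9(p_g+1)/7<\frac43(p_g-3)$. A nondegenerate surface in $\mathbb P^r$, $r>9$, of degree less than $\frac43(r-2)$ is ruled by lines ([Xi3], Lemma 1). So this applies to $W$.

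A general member $F$ of the induced pencil imposes two conditions on $|K|$. Hence some canonical divisor contains $\lfloor(p_g-1)/2\rfloor$ members. As in Step 1 above, $K\cdot F\le19$ and the pencil is a fibration $X\to B$, with $g\le10$.

Let $V\subset E=E(J)$ be the subbundle of rank $2$ with $H^0(V\otimes\omega_B)=H^0(K)$, and put $U=E/V$. Suppose first that $g\ge3$. Then
$$\deg U+(g-2)(b-1)\le h^0(U\otimes\omega_B)\le h^0(V^*). \tag{5.2.1}$$
Since $E$ is nef, every subsheaf of $V^*$ has degree at most $\deg U$. Applying this to the subsheaf generated by global sections gives $h^0(V^*)\le\deg U+2$. So $b\le3$ by (5.2.1).

Since $V\otimes\omega_B$ is generically generated, we also have $h^0(V^*)\le2b$. Thus $\deg U$ is bounded. On the other hand $\deg E=\chi(\mathcal O_X)-(g-1)(b-1)$ is large, so $h^0(E(-3x))>0$ for $x\in B$.

The last inequality also holds if $g=2$. In that case $\chi(\mathcal O_X)\ge7(p_g-2)/9$ gives $b\le2p_g/9+3$, and so
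$$\chi(E(-3x))=\chi(\mathcal O_X)-3b-3>0 .$$

In both cases $|K|$ contains the pullback of the very ample system $|K_B+3x|$, up to a fixed part. So $\varphi$ separates general fibres and $7\le\deg\varphi\le2g-2$. Hence $g\ge5$.

Corollary 3.2 now gives $A$ of bounded height with $0\ne E(J/A)\subset V$. If $J/A$ were an elliptic curve, the sections of $E(J/A)\otimes\omega_B$ would form a subspace of bounded codimension in $H^0(K)$. Theorem 4.1 would then give $g\le4$. Hence $E(J/A)=V$. ∎

## 6. Pencils of genus 2 and examples

**Theorem 6.1.** *In the situation of Corollary 4.2, assume that $g=2$. Then $K^2=(7-6/N)\,p_g+O(1)$, with an absolute implied constant.*

*Proof.* Here $A$ and $P$ are elliptic curves, each of degree $N$ for the theta divisor. We have $b\le1$ and $h(A)\le1$, so $s(A)$ is bounded. Also $K^2=K_f^2+O(1)$ and $p_g=\deg E+O(1)$.

*Case 1: $N\ge3$.* By Step 3 of Theorem 4.1, $J$ is semistable wherever $A$ has good reduction, hence so is $f$. By [Ta], each of the boundedly many remaining fibres changes $K_f^2$ and $\deg E$ by a bounded amount, relative to the modular invariants.

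We may therefore pass to a semistable model, dividing all invariants by the degree of the base change. Let $\lambda$ be the degree of the Hodge bundle. Let $\delta_0$ and $\delta_1$ be the numbers of nonseparating and separating nodes. The relations $10\lambda=\delta_0+2\delta_1$ and $K_f^2=12\lambda-\delta_0-\delta_1$ give
$$K_f^2=7\lambda-\delta_0/2 .$$

Consider a point $x$ where $P$ and $A$ have types $I_m$ and $I_{m'}$, with primitive vanishing cycles $\alpha$ and $\alpha'$. Let $e$ run over the vanishing cycles of the $\delta_0(x)$ nonseparating nodes. The Picard–Lefschetz formula gives
$$\sum_e e\otimes e=\frac{m\,\alpha\otimes\alpha+m'\,\alpha'\otimes\alpha'}{N}. \tag{6.1.1}$$
We claim that
$$m/N\le\delta_0(x)\le m/N+2Nm'. \tag{6.1.2}$$

If $mm'=0$, then (6.1.1) gives $\delta_0(x)=(m+m')/N$, and the claim holds. Otherwise the cycles $e$ span a primitive lattice of rank $2$. In a suitable basis they are among $\pm(1,0),\pm(0,1),\pm(1,1)$. Evaluating the form $u^2-uv+v^2$ on (6.1.1) gives the lower bound.

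The quotient of this lattice by $\mathbb Z\alpha+\mathbb Z\alpha'$ is killed by $N$. So there is another basis in which $\alpha=(1,0)$ and $\alpha'=(a,a')$, with $0\le a<a'\le N$. Evaluating $u^2+v^2$ in this basis gives the upper bound.

The sums of $m$ and of $m'$ over all points are $12$ times the heights of $P$ and of $A$. So (6.1.2) gives $\delta_0=12\lambda/N+O(1)$, and the result follows.

*Case 2: $N=2$.* Now $X$ is birational to a double cover of an elliptic surface $Y'\to B$ with Jacobian $A$. The branch divisor has degree $2$ on the fibres and is divisible by $2$, so $Y'$ has no multiple fibres. As $h(A)\le1$, we may choose $Y'$ with boundedly many singular fibres, all with simple normal crossings and of finitely many types.

At a smooth point of a reduced fibre, the horizontal part of the branch divisor has multiplicity at most $2$. At a node it has multiplicity at most $1$. So the branch divisor has multiplicity at most $3$ at every step of the canonical resolution. Hence the double cover $X'$ has canonical singularities.

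If the branch divisor lies in $|2\beta|$, then
$$K_{X'}^2-4\chi(\mathcal O_{X'})=2K_{Y'}\cdot(K_{Y'}+\beta)-8\chi(\mathcal O_{Y'})=O(1).$$
Indeed $K_{Y'}$ is numerically a bounded combination of fibre components, and $\beta$ has bounded degree on each of them. For the same reason the negative part of $K_{Y'}+\beta$, which is supported on the singular fibres, has bounded coefficients. Hence $K_X^2=K_{X'}^2+O(1)=4p_g+O(1)$. ∎

We finish by showing that all five cases exist. The families are classical (see [Be] and [Xi1]).

**Proposition 6.2.** *For each $N\in\{2,\dots,6\}$ there are surfaces as in Theorem 6.1 with arbitrarily large $p_g$.*

*Proof.* Fix an elliptic curve $A$. For $N=2$, take a double cover of $A\times\mathbb P^1$ branched along a smooth member of $|2\beta|$, where $\beta=\mathcal O_A(0)\boxtimes\mathcal O(n)$. Its canonical system is the pullback of $|\mathcal O_A(0)\boxtimes\mathcal O(n-2)|$, which is composed with a pencil of genus $2$.

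For $N\ge3$, let $P$ be the universal elliptic curve over the modular curve $X(N)$. Glue $P$ and $A$ along an anti-isometry of their $N$-torsion. The result is a principally polarized abelian surface. It is indecomposable, because its only elliptic subgroups are $P$ and $A$, and both have degree $N$. So it is the Jacobian of a genus $2$ fibration with Hodge bundle $E(P)\oplus\mathcal O$.

For $N\le5$ the curve $X(N)$ is rational, and we pull back by maps $\mathbb P^1\to X(N)$ of large degree. For $N=6$ it has genus one. We pull back by étale covers of large degree, and then twist by the hyperelliptic involution along a connected étale double cover.

In each case the summand coming from $A$ contributes no canonical forms. The canonical map is therefore composed with the fibration, and $p_g$ is arbitrarily large. ∎
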